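\documentclass[preprint,12pt]{elsarticle}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{defn}{Definition}[section]
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\newcommand\R{\mathbb{R}}
\newcommand\T{\mathbb{T}}
\newcommand\cD{\mathcal{D}}
\newcommand\cC{\mathcal{C}}
\newcommand\cR{\mathcal{R}}
\newcommand\cX{\mathcal{X}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}

\begin{document}

\begin{frontmatter}

\title{Global regularity of large solutions to the two-dimensional compressible fluid model of Korteweg type with general viscosity and capillarity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the barotropic Navier-Stokes-Korteweg system on $\T^2$ and $\R^2$ for data of arbitrary size and without symmetry. Earlier regularity theorems for such data require algebraic relations between the viscosities and the capillarity $\kappa$. We prove global regularity with no such relation. The coefficients are arbitrary on any compact range of densities and obey only growth conditions at zero and infinite density, the main one being $\rho^2\kappa(\rho)\to\infty$. Constant viscosities, non-monotone pressures and zero sound speed are allowed. After any positive time, the solution and all its derivatives are bounded in terms of the mass and the energy alone. On the torus, every finite-energy datum therefore generates a global solution that is smooth for $t>0$. For the classical system with constant viscosity and constant capillarity, it follows that no singularity can occur unless vacuum forms. The proof combines density-weighted estimates, a gauge for the capillary terms and a logarithmic Sobolev inequality.
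\end{abstract}

\end{frontmatter}

\section{Introduction}

In the diffuse interface description of a liquid-vapor flow, surface tension enters through a stress that depends on the density gradient. The idea goes back to Van der Waals and Korteweg, and the equations in their present form are due to Dunn and Serrin \cite{DS}. For barotropic flows they read
\begin{equation}\label{NSK}
\left\{
\begin{array}{l}
\partial_t\rho+\dv(\rho u)=0,\\[1mm]
\partial_t(\rho u)+\dv(\rho u\otimes u)+\nabla P(\rho)=\dv S+\dv K .
\end{array}\right.
\end{equation}
Here $\rho>0$ is the density, $u$ the velocity and $P$ the pressure. The viscous stress and the capillary force are
$$S=2\mu(\rho)\mathbb{D}u+\lambda(\rho)\dv u\,\mathrm{Id},\qquad
\dv K=\rho\nabla\Big(\kappa(\rho)\Delta\rho+\frac12\kappa'(\rho)|\nabla\rho|^2\Big),$$
where $\mathbb{D}u$ is the symmetric part of $\nabla u$. We work in $\Omega=\T^2=\R^2/\mathbb{Z}^2$ or $\Omega=\R^2$ and prescribe
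\begin{equation}\label{data}
(\rho,u)|_{t=0}=(\rho_0,u_0).
\end{equation}
On $\R^2$ the state at infinity is normalized to be $(1,0)$.

Local solutions and small global solutions of \eqref{NSK} are well understood. They were constructed by Hattori and Li \cite{HL} in Sobolev spaces and by Danchin and Desjardins \cite{DD} in critical Besov spaces. Kotschote \cite{Ko} treated the local problem in bounded domains, and Charve, Danchin and Xu \cite{CDX} proved Gevrey regularity. For zero sound speed, Chikami and Kobayashi \cite{CK} obtained small global solutions in the $L^2$ framework, and Song and Xu \cite{SX} did so in the $L^p$ framework.

For large data, one-dimensional results cover many coefficients; see for instance \cite{CCDZ}. In higher dimensions, the large-data theory has been built on the Bresch-Desjardins relation $\lambda=2(\rho\mu'-\mu)$, which yields an additional entropy and global weak solutions \cite{BDL,J,AS}. If $\kappa$ is also a suitable multiple of $\mu'^2/\rho$, an effective velocity removes the third-order term. Haspot \cite{H17} introduced this approach to large strong solutions in the isothermal quantum case. Huang, Meng and Zhang \cite{HMZ} pointed out a difficulty in his argument and proved global regularity on $\T^2$ and $\T^3$ for $\mu=\rho$, $\lambda=0$, $\kappa=1/\rho$. The whole space is treated in \cite{HGL,GHL}. The method was extended in \cite{GHMZ,HLZ,HM} to
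\begin{equation}\label{BD}
\mu=\mu_0\rho^\alpha,\qquad \lambda=2(\alpha-1)\mu_0\rho^\alpha,\qquad \kappa=\varepsilon^2\alpha^2\rho^{2\alpha-3},\qquad 0<\varepsilon\le\mu_0,
\end{equation}
under restrictions on $\alpha<1$, on $\varepsilon/\mu_0$ and on the pressure. These are exact identities between the coefficients. They exclude constant viscosities, and they are destroyed by a small perturbation.

Much less is known without this structure. For constant coefficients in two dimensions, the global weak solutions of Danchin and Desjardins \cite{DD} require small energy and assume upper and lower bounds on the density. Haspot \cite{H08} removed the assumed upper bound. In \cite{H11} he obtained small-energy weak solutions for general viscosities and a capillarity proportional to $\rho^{-2}$.

Song and Xu \cite{SX} asked \textit{whether large solutions exist for general viscosity and capillarity coefficients}. We give a positive answer in dimension two, under growth conditions at the two ends of the density range.

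\subsection{Reformulation and main results}

We use the variables
$$\ell=\log\rho,\qquad \psi=\psi(\rho)=\int_1^\rho\sqrt{\kappa(s)}\,ds,\qquad b=\rho\sqrt{\kappa},\qquad m=\sqrt\kappa\,\Delta\psi .$$
Then $\nabla\psi=b\nabla\ell$ and $\dv K=\rho\nabla m$. The energy is
$$E=\int_\Omega\Big(\frac12\rho|u|^2+\frac12|\nabla\psi|^2+\Pi(\rho)\Big)dx,\qquad
\Pi(\rho)=\rho\int_1^\rho\frac{P(s)-P(1)}{s^2}\,ds .$$
The functions $\mu,\lambda,\kappa,P$ are smooth on $(0,\infty)$, and our assumptions on them are the following.
\begin{itemize}
\item[$(H_1)$:] $\mu>0$, $\mu+\lambda\ge0$, $\kappa>0$, and
$$|\lambda|+\rho|\lambda'|+\rho|\mu'|\le C\mu,\qquad \rho|\kappa'|\le C\kappa .$$
\item[$(H_2)$:] $\rho^2\kappa(\rho)\to\infty$ as $\rho\to0$ and as $\rho\to\infty$.
\item[$(H_3)$:] $\rho\le C\mu(\rho)^2\big(1+\psi(\rho)^2\big)$.
\item[$(H_4)$:] $|P'(\rho)|\le C(\rho^n+\rho^{-n})$ for some $n$. If $\Omega=\T^2$, then $\Pi\ge-C(1+\rho)$. If $\Omega=\R^2$, then $\Pi\geq0$, and $\Pi\ge c>0$ outside a compact subset of $(0,\infty)$.
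\end{itemize}
We say that the data have \textit{size at most} $\Lambda$ if $E(0)\le\Lambda$ and, when $\Omega=\T^2$, also $\Lambda^{-1}\le\int\rho_0\,dx\le\Lambda$. A \textit{strong solution} on $[0,T)$ is one with
$$(\log\rho,u)\in C([0,T);H^4\times H^3)\cap L^2_{loc}([0,T);H^5\times H^4).$$

\begin{thm}\label{thm1}
Let $\Omega=\T^2$ or $\R^2$, and assume $(H_1)$--$(H_4)$. For every $(\rho_0,u_0)$ with $(\log\rho_0,u_0)\in H^4\times H^3$, the problem \eqref{NSK}--\eqref{data} has a unique global strong solution, which is smooth for $t>0$. If the data have size at most $\Lambda$, then for all $\tau>0$ and $j\in\mathbb{N}$,
\begin{equation}\label{bound}
\sup_{t\ge\tau}\|(\log\rho,u)(t)\|_{W^{j,\infty}}\le C,
\end{equation}
where $C$ depends only on $\tau$, $j$, $\Lambda$ and the functions $\mu,\lambda,\kappa,P$.
\end{thm}

\begin{rem}
Apart from the sign conditions, $(H_1)$--$(H_3)$ do not restrict the coefficients on any compact range of densities. Suppose that $\mu,\lambda$ are multiples of $\rho^{\alpha_0}$ and $\kappa$ is a multiple of $\rho^{\beta_0}$ near $0$, with exponents $\alpha_\infty,\beta_\infty$ near infinity. The growth conditions then amount to
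$$\beta_0<-2<\beta_\infty,\qquad 2\alpha_0+\beta_0\le-1\le2\alpha_\infty+\beta_\infty .$$
For example, Theorem \ref{thm1} applies to \textit{all constant viscosities} $\mu>0$, $\mu+\lambda\ge0$, with any capillarity that is a positive constant for $\rho\ge\varepsilon$ and equals $\rho^{-3}$ near $0$. Here $\varepsilon>0$ is arbitrarily small.

Condition $(H_4)$ holds for $P=\rho^\gamma$ with any $\gamma>0$, and for the zero sound speed law $P=(\rho-1)^3$. On $\T^2$ it holds for every polynomial with positive leading coefficient, including cubic laws with a spinodal region.
\end{rem}

A solution whose density stays away from zero does not see the coefficients near $\rho=0$. This gives a continuation criterion for the classical models.

\begin{cor}\label{cor1}
Let $T^*$ be the lifespan of a strong solution of \eqref{NSK}--\eqref{data}.
\begin{itemize}
\item[$(i)$] Let $\mu=\mu_0\rho^\alpha$, $\lambda=\lambda_0\rho^\alpha$, $\kappa=\kappa_0\rho^\beta$, where $\mu_0,\kappa_0>0$, $\mu_0+\lambda_0\ge0$, $\beta>-2$ and $2\alpha+\beta\ge-1$. Assume $(H_4)$. If $T^*<\infty$, then $\inf_{[0,T^*)\times\Omega}\rho=0$.
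\item[$(ii)$] Let $\Omega=\T^2$, and let $\mu>0$, $\lambda\ge-\mu$, $\kappa>0$ and $P$ be arbitrary smooth functions. If $T^*<\infty$, then $\log\rho$ is unbounded on $[0,T^*)\times\T^2$.
\end{itemize}
\end{cor}

Part $(i)$ covers constant viscosities and the shallow-water viscosity $\mu=\mu_0\rho$, each with constant or quantum ($\beta=-1$) capillarity, for every ratio $\kappa_0/\mu_0^2$. Since \eqref{bound} involves only the size of the data, we can also reach the energy space.

\begin{thm}\label{thm2}
Let $\Omega=\T^2$, and assume $(H_1)$--$(H_4)$. Let $\rho_0>0$ a.e., $\psi(\rho_0)\in H^1$ and $\sqrt{\rho_0}u_0\in L^2$. Then \eqref{NSK} has a smooth solution on $(0,\infty)\times\T^2$ that satisfies \eqref{bound} and
$$\big(\psi(\rho),\sqrt\rho\,u\big)(t)\to\big(\psi(\rho_0),\sqrt{\rho_0}\,u_0\big)\quad\mbox{in } H^1\times L^2\ \mbox{ as } t\to0 .$$

For these solutions, and for those of Theorem \ref{thm1} on $\T^2$, work in the Galilean frame where $\int\rho u\,dx=0$. As $t\to\infty$, $u(t)\to0$ in $C^\infty$, and every limit point of $\rho(t)$ in $C^\infty$ solves $\sqrt\kappa\Delta\psi-\Pi'(\rho)=\mathrm{const}$. If $P'\ge0$, then $\rho(t)\to\int\rho_0\,dx$ in $C^\infty$.
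\end{thm}

\begin{rem}
The data in Theorem \ref{thm2} need not be bounded or bounded away from vacuum; we do not claim uniqueness for them. Condition $(H_2)$ excludes a single power law for $\kappa$ on all of $(0,\infty)$, so our theorems do not contain the results for \eqref{BD}. We do not decide whether vacuum can form when $\kappa$ is constant down to $\rho=0$, and the method is limited to dimension two.
\end{rem}

\subsection{Motivation and strategy}

Set $\nu=2\mu+\lambda$. Linearize \eqref{NSK} at a constant density $\rho$ and drop the pressure. The compressible part has the eigenvalues
$$\frac12\Big(-\bar\nu\pm\sqrt{\bar\nu^2-4\bar\kappa}\Big)|\xi|^2,\qquad \bar\nu=\frac{\nu}{\rho},\quad\bar\kappa=\frac{b^2}{\rho}.$$
Whatever the sign of $\bar\nu^2-4\bar\kappa$, the slower damping rate is comparable to $\sigma|\xi|^2$, where
\begin{equation}\label{sigma}
\sigma=\Big(\frac\rho\mu+\frac\mu{b^2}\Big)^{-1}.
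\end{equation}
In dimension two the energy is scaling invariant, so one may hope to argue as for the incompressible Navier-Stokes equations. The obstacle is that the energy does not bound the density from above or below. The Brezis-Gallouet inequality \cite{BG,BW} bounds $\|\psi\|_{L^\infty}^2$ by the logarithm of a higher norm, and Gronwall's lemma can absorb one such logarithm. Unweighted estimates lose far more than that. We therefore keep every power of the density inside the integrals.

The first step is to make weighted estimates available. By $(H_2)$, the energy bounds $\nabla\log\rho$ in $L^2$, so the coefficients are Muckenhoupt weights with controlled constants. This consequence of $\nabla\log\rho\in L^2$ was noted by Haspot \cite{H08}. It yields weighted Korn and elliptic inequalities, which we complement with a two-weight Ladyzhenskaya inequality.

The second step bounds $\int\!\!\int\sigma|\nabla^2\psi|^2$. As in \cite{BDL}, we test the momentum equation with the gradient of a function of the density. We choose this function so that the capillary term is an exact square for moderate densities, while its error for extreme densities is small by $(H_2)$. No relation between the coefficients is needed.

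The third step is an estimate of $\nabla u$ and $\nabla^2\psi$. The weight $b/\sqrt\rho$ cancels the worst interaction between $\dv u$ and $\Delta\psi$. This is the gauge of Benzoni-Gavage, Danchin and Descombes \cite{BDD} for the Euler-Korteweg system. We control the remaining interaction by giving the vorticity the additional weight $1+\sqrt\rho/\mu$, and we recover the dissipation of the density by a cross term of Kawashima type (compare \cite{KSX}). The only loss is a factor $1+\|\rho/\mu^2\|_{L^\infty}$, which is at most one logarithm by $(H_3)$.

Section 2 contains the weighted inequalities, and Section 3 proves the main results. The Appendix records the standard parabolic theory that we use.

\section{Density weights and weighted inequalities}

In this section and in Sections 3.1 and 3.2, we assume $(H_1)$--$(H_4)$. We consider the maximal strong solution of Proposition \ref{local} at times $0<t<T^*$, for data of size at most $\Lambda$. Constants, including those implicit in $\lesssim$ and $O(\cdot)$, depend only on $\Lambda$ and the coefficients unless stated otherwise. We write $\int=\int_\Omega dx$, $\|\cdot\|_p=\|\cdot\|_{L^p}$, $\|\cdot\|=\|\cdot\|_2$, and
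$$\delta=\dv u,\qquad \zeta=\curl u=\partial_1u_2-\partial_2u_1,\qquad \mathbb{D}^\circ u=\mathbb{D}u-\tfrac12\delta\,\mathrm{Id}.$$

\subsection{Energy bounds and weights}

Multiplying the momentum equation by $u$ gives
\begin{equation}\label{energy}
\frac{dE}{dt}+\int\big(2\mu|\mathbb{D}^\circ u|^2+(\mu+\lambda)\delta^2\big)=0 .
\end{equation}
On $\T^2$, mass and momentum are conserved. The mean velocity $\int\rho u/\int\rho$ is bounded in terms of $\Lambda$, and a Galilean transformation removes it without increasing $E$. We therefore assume $\int\rho u=0$ on $\T^2$.

By $(H_2)$, $\inf b>0$ and $b_R:=\inf_{|\ell|\ge R}b\to\infty$ as $R\to\infty$. Hence
\begin{equation}\label{pointwise}
|\ell|\lesssim|\psi|,\qquad|\nabla\ell|\lesssim|\nabla\psi| .
\end{equation}
From \eqref{energy} and $(H_4)$,
\begin{equation}\label{basic}
\|\sqrt\rho\,u\|+\|\nabla\psi\|+\|\nabla\ell\|\lesssim1,\qquad
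\|\nabla\ell\|_{L^2(\{|\ell|\ge R\})}\lesssim b_R^{-1}.
\end{equation}

From now on the coefficients are regarded as functions of $\ell$, and a dot denotes $d/d\ell$.

\begin{defn}
An $L$-weight is a smooth positive function $W$ of $\ell\in\R$ with $|\dot W|\le LW$. A weight is an $L$-weight for some $L$.
\end{defn}

By $(H_1)$, the functions $\rho,\mu,\kappa,b$ are weights. Sums, products and real powers of weights are weights. Every $L$-weight satisfies $W(\ell)\le e^{L|\ell-\ell'|}W(\ell')$.

For $R>0$ choose a smooth $\chi_R$ that vanishes on $[-R,R]$ and satisfies $0\le\dot\chi_R\le1$ and $|\chi_R(\ell)-\ell|\le R+1$. The \textit{flattened weight} $W^R=W\circ\chi_R$ is an $L$-weight with the same $L$. It is constant for $|\ell|\le R$, and
\begin{equation}\label{flat}
e^{-L(R+1)}W\le W^R\le e^{L(R+1)}W .
\end{equation}

On $\T^2$ let $G=\T^2$ and $\ell_0=0$. On $\R^2$ let $G=\{|\ell|>\ell_0\}$, where $\ell_0>0$ is so large that $\Pi\ge c$ whenever $|\ell|>\ell_0$. Outside $G$, every weight is bounded above and below.

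\begin{lem}\label{exp}
For every $p<\infty$, $\int_Ge^{p|\ell|}dx\le C_p$. In particular, every weight is bounded in $L^p(G)$.
\end{lem}

\begin{proof}
We use Trudinger's inequality \cite{Tr}: for every square $B\subset\R^2$,
\begin{equation}\label{trud}
\frac1{|B|}\int_Be^{p|f-f_B|}dx\le C\exp\big(Cp^2\|\nabla f\|_{L^2(B)}^2\big),
\end{equation}
where $f_B$ is the mean of $f$ on $B$. On $\T^2$, Jensen's inequality and \eqref{trud} give $e^{\bar\ell}\le\int\rho\lesssim e^{\bar\ell}$ for $\bar\ell=\int\ell$. So $|\bar\ell|\lesssim1$, and \eqref{trud} gives the claim.

On $\R^2$ we have $|G|\le\Lambda/c$. The function $f=(|\ell|-\ell_0)_+$ vanishes outside $G$, so $\|f\|_k\le C\sqrt k\,|G|^{1/k}\|\nabla f\|$ for all $k\ge1$. Summing the exponential series gives the claim.
\end{proof}

\subsection{Weighted elliptic and interpolation estimates}

Recall that $\varpi>0$ is an $A_2$ weight if the product of the means of $\varpi$ and $1/\varpi$ over squares is bounded. The Hardy-Littlewood maximal operator $M$ is then bounded on $L^2(\varpi\,dx)$. So are the Fourier multipliers that are smooth away from the origin and homogeneous of degree zero. Their norms are controlled by the $A_2$ constant \cite{Mu,CF}. The same holds on $\T^2$, where the multipliers act on functions of mean zero.

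\begin{prop}\label{CZ}
Let $W$ be an $L$-weight and $j=1,2$. With constants that depend on $W$ only through $L$,
\begin{gather*}
\|W\nabla u\|\lesssim\|W\mathbb{D}^\circ u\|,\qquad \|W\nabla^{j+1}\psi\|\lesssim\|W\nabla^{j-1}\Delta\psi\|,\\
\|W\nabla^ju\|\lesssim\|W\nabla^{j-1}\delta\|+\|W\nabla^{j-1}\zeta\| .
\end{gather*}
\end{prop}

\begin{proof}
On a square $B$ we have $\big(W(\ell)/W(\ell_B)\big)^{\pm2}\le e^{2L|\ell-\ell_B|}$. By \eqref{trud} and \eqref{basic}, $W^2$ is an $A_2$ weight whose constant depends on $W$ only through $L$. The operators $\mathbb{D}^\circ$, $\Delta$ and $(\dv,\curl)$ have injective symbols. For the first, the traceless symmetric part of $\xi\otimes v$ has norm $|\xi||v|/\sqrt2$. So in each inequality the derivatives on the left are obtained from those on the right by multipliers of degree zero.
\end{proof}

\begin{prop}\label{Lady}
Let $W_1,W_2$ be $L$-weights. Let $f$ be $u$, $\zeta$, or a spatial derivative of positive order of $u$ or $\psi$. With a constant that depends on the weights only through $L$,
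\begin{equation}\label{lady}
\big\|(W_1W_2)^{1/2}f\big\|_4^2\lesssim\|W_1f\|\,\|W_2\nabla f\| .
\end{equation}
\end{prop}

\begin{proof}
We first show that
\begin{equation}\label{poinc}
\|W_2f\|\lesssim\|W_2\nabla f\|\qquad\mbox{if }\Omega=\T^2 .
\end{equation}
Let $\bar f=\int f$. Since $|f-\bar f|\lesssim M(|\nabla f|)$ pointwise, $\|W_2(f-\bar f)\|\lesssim\|W_2\nabla f\|$. Only $f=u$ can have nonzero mean. In that case $\bar u\int\rho=-\int\rho(u-\bar u)$, so
$$\|W_2\bar u\|\lesssim\|W_2\|\,\|\rho/W_2\|\,\|W_2(u-\bar u)\|\lesssim\|W_2\nabla u\|$$
by Lemma \ref{exp}. This proves \eqref{poinc}.

Now let $z=(W_1W_2)^R|f|^2$. Sobolev's inequality gives $\|z\|\lesssim\|\nabla z\|_1+\|z\|_1$, and the last term is absent on $\R^2$. The flattened weight is constant for $|\ell|\le R$. Hence, by \eqref{flat}, \eqref{poinc} and \eqref{basic},
$$\|z\|\le Ce^{2L(R+1)}\|W_1f\|\,\|W_2\nabla f\|+CLb_R^{-1}\|z\|,$$
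with $C$ independent of $R$. Fix $R$ so that $CLb_R^{-1}\le1/2$, and use \eqref{flat} once more.
\end{proof}

\begin{cor}\label{log}
For any two fixed weights $W_1,W_2$,
\begin{gather}
\|W_1\nabla\psi\|^2\lesssim1+\|W_2\nabla^2\psi\|,\label{low}\\
\|\psi\|_\infty^2\lesssim\log\big(e+\|W_2\nabla^2\psi\|\big).\label{logineq}
\end{gather}
\end{cor}

\begin{proof}
By \eqref{lady} and \eqref{basic}, $\|W_2^{1/2}\nabla\psi\|_4^2\lesssim\|W_2\nabla^2\psi\|$. Splitting $\Omega$ into $G$ and its complement, we get
$$\|W_1\nabla\psi\|^2\lesssim\|\nabla\psi\|^2+\|W_1^2/W_2\|_{L^2(G)}\|W_2^{1/2}\nabla\psi\|_4^2,$$
and \eqref{low} follows from Lemma \ref{exp}.

Next let $f=(|\psi|-c_0)_+$, where $c_0$ is the maximum of $|\psi|$ over $|\ell|\le\ell_0$. This function vanishes outside $G$, and $|\psi|\lesssim e^{C|\ell|}$ because $\dot\psi=b$ is a weight. Hence $\|f\|_{H^1}+\|f\|_3\lesssim1$, and
$$\|\nabla f\|_3\le\|W_2^{-1/2}\|_{L^{12}(G)}\|W_2^{1/2}\nabla\psi\|_4\lesssim\|W_2\nabla^2\psi\|^{1/2}.$$
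The Brezis-Gallouet-Wainger inequality \cite{BG,BW} states that
$$\|f\|_\infty\le C(1+\|f\|_{H^1})\log^{1/2}(e+\|f\|_{W^{1,3}}),$$
which gives \eqref{logineq}.
\end{proof}

\section{Global regularity and large-time behavior}

Let $D_t=\partial_t+u\cdot\nabla$. The mass equation gives $D_t\ell=-\delta$ and $D_t\psi=-b\delta$. The weight $\sigma$ of \eqref{sigma} satisfies
\begin{equation}\label{sig}
\rho\sigma\le\mu,\qquad\mu\sigma\le b^2,\qquad\sqrt\rho\,\sigma\le\frac b2 .
\end{equation}
Set
$$V=\int\mu|\nabla u|^2,\qquad\cD=V+\int\sigma|\nabla^2\psi|^2 .$$
The energy is bounded below, so \eqref{energy} and Proposition \ref{CZ} give
\begin{equation}\label{V}
\int_0^{T^*}V\,dt\lesssim1 .
\end{equation}

\subsection{Dissipation of the density}

\begin{prop}\label{first}
If $0\le t_1<t_2<T^*$ and $t_2-t_1\le1$, then $\int_{t_1}^{t_2}\cD\,dt\lesssim1$.
\end{prop}

\begin{proof}
For $R$ to be chosen, let $g$ be the flattening $(\rho\sigma/b)^R$, and set
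$$\tilde\sigma=\frac{gb}\rho=g\sqrt\kappa,\qquad\varphi=\frac g\rho\nabla\psi=\tilde\sigma\nabla\ell,\qquad I=\int\rho u\cdot\varphi .$$
Both $g$ and $\tilde\sigma$ are $L$-weights with $L$ independent of $R$. The momentum equation gives
\begin{equation}\label{dI}
\frac{dI}{dt}=\int\rho\nabla m\cdot\varphi-\int S:\nabla\varphi-\int\nabla P\cdot\varphi+\int\rho u\cdot D_t\varphi .
\end{equation}

\noindent\textit{Step 1: The capillary term}

Integrating by parts,
$$\int\rho\nabla m\cdot\varphi=-\int\tilde\sigma|\Delta\psi|^2-\int\sqrt\kappa\,\dot g\,\Delta\psi\,\nabla\ell\cdot\nabla\psi .$$
Since $\dot g=0$ for $|\ell|\le R$, the last integral is at most
$$Lb_R^{-1}\|\tilde\sigma^{1/2}\Delta\psi\|\,\|\tilde\sigma^{1/4}\nabla\psi\|_4^2\le Cb_R^{-1}\|\tilde\sigma^{1/2}\Delta\psi\|^2$$
in absolute value. Here we used \eqref{lady} with the weights $1$ and $\tilde\sigma^{1/2}$, then \eqref{basic} and Proposition \ref{CZ}. The constant $C$ does not depend on $R$, because those estimates depend on the weights only through $L$. Fix $R$ so that $Cb_R^{-1}\le1/2$. From now on $\tilde\sigma$ is comparable to $\sigma$, by \eqref{flat}. Proposition \ref{CZ} then gives
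\begin{equation}\label{coerc}
\int\rho\nabla m\cdot\varphi\le-c\int\sigma|\nabla^2\psi|^2 .
\end{equation}

\noindent\textit{Step 2: The other terms}

By \eqref{lady}, \eqref{basic} and \eqref{sig},
\begin{equation}\label{L4a}
\|\sigma^{1/4}\nabla\psi\|_4^2\lesssim\cD^{1/2},\qquad\|\rho^{1/2}\sigma^{1/4}u\|_4^2\lesssim\|(\rho\sigma)^{1/2}\nabla u\|\le V^{1/2}.
\end{equation}
We have $|S|\lesssim\mu|\nabla u|$ and $|\nabla\varphi|\lesssim\sigma b^{-1}(|\nabla^2\psi|+|\nabla\psi|^2)$. Since $\mu\sigma/b\le(\mu\sigma)^{1/2}$,
$$\Big|\int S:\nabla\varphi\Big|\lesssim V^{1/2}\big(\|\sigma^{1/2}\nabla^2\psi\|+\|\sigma^{1/4}\nabla\psi\|_4^2\big)\lesssim V^{1/2}\cD^{1/2}.$$
By $(H_4)$, $|\nabla P\cdot\varphi|$ is bounded by a weight times $|\nabla\psi|^2$. So its integral is $O(1+\cD^{1/2})$, by \eqref{low}.

Finally, $\varphi$ is the gradient of a function of $\ell$ whose material derivative is $-\tilde\sigma\delta$. Hence $D_t\varphi_i=-\partial_i(\tilde\sigma\delta)-\partial_iu\cdot\varphi$, and
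$$\int\rho u\cdot D_t\varphi=\int\rho\tilde\sigma\big(\delta^2+\delta\,u\cdot\nabla\ell-(u\cdot\nabla u)\cdot\nabla\ell\big).$$
By \eqref{sig} and \eqref{L4a}, the absolute value of this integral is bounded by a constant times
$$V+\|(\rho\sigma)^{1/2}\nabla u\|\,\|\rho^{1/2}\sigma^{1/4}u\|_4\|\sigma^{1/4}\nabla\psi\|_4\lesssim V^{1/2}\cD^{1/2}.$$

Inserting these bounds and \eqref{coerc} in \eqref{dI}, and using Young's inequality, we obtain
$$\frac{dI}{dt}+c\,\cD\lesssim1+V .$$
By \eqref{sig} and \eqref{basic}, $|I|\lesssim\int\sqrt\rho\,|u||\nabla\psi|\lesssim1$. Integrating in time and using \eqref{V} finishes the proof.
\end{proof}

\subsection{The gauged estimate for $\nabla u$ and $\nabla^2\psi$}

Introduce
$$q=\Delta\psi,\qquad\omega=\frac b{\sqrt\rho},\qquad N=1+\frac{\sqrt\rho}\mu,\qquad\Gamma=\|N\|_\infty .$$
The functions $\omega$ and $N$ are weights. By \eqref{sigma},
\begin{equation}\label{N}
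\frac1{\mu\sigma}=\frac\rho{\mu^2}+\frac1{b^2}\lesssim N^2 .
\end{equation}
Define
\begin{gather*}
X=\int\omega\big(\rho\delta^2+N\rho\zeta^2+q^2\big),\\
Y_u=\int\omega\mu\big(|\nabla\delta|^2+N|\nabla\zeta|^2\big),\qquad Y_\psi=\int\omega\sigma|\nabla q|^2,\qquad Y=Y_u+Y_\psi .
\end{gather*}
Proposition \ref{CZ} gives
\begin{equation}\label{full}
\begin{gathered}
\int\omega\big(\rho|\nabla u|^2+|\nabla^2\psi|^2\big)\lesssim X,\\
\int\omega\mu|\nabla^2u|^2\lesssim Y_u,\qquad\int\omega\sigma|\nabla^3\psi|^2\lesssim Y_\psi .
\end{gathered}
\end{equation}

\begin{prop}\label{second}
There is a functional $\cX$ with $X/2\le\cX\le2X$ such that
\begin{equation}\label{loglog}
\frac d{dt}\log\log(e+\cX)\lesssim1+\cD .
\end{equation}
\end{prop}

\begin{proof}
\noindent\textit{Step 1: The nonlinear integrals}

Put $\Theta=\Gamma(\cD XY)^{1/2}$ and
\begin{align*}
Q&=\int\omega\big(\mu|\nabla u|^2+\sigma|\nabla^2\psi|^2\big)|\nabla\psi|^2,\\
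\cC&=\int\omega|\nabla u|\big(\rho|\nabla u|^2+N\rho\zeta^2+|\nabla^2\psi|^2\big).
\end{align*}
We claim that
\begin{equation}\label{nonlin}
\Gamma Q+\cC+\int\omega|\nabla u||\nabla^2\psi||\nabla\psi|^2\lesssim\Theta .
\end{equation}
Proposition \ref{Lady} and \eqref{full} give
\begin{gather}
\|\omega^{1/4}\mu^{1/2}\nabla u\|_4^2\lesssim(\cD Y)^{1/2},\qquad\|\omega^{1/4}\nabla\psi\|_4^2\lesssim X^{1/2},\label{L4b}\\
\|\omega^{1/2}\sigma^{1/4}\nabla^2\psi\|_4^2\lesssim(XY)^{1/2},\label{L4c}\\
\|\omega^{1/2}(\rho\mu)^{1/4}\nabla u\|_4^2+\|(N\omega)^{1/2}(\rho\mu)^{1/4}\zeta\|_4^2\lesssim(XY)^{1/2}.\label{L4d}
\end{gather}
The pairs $(W_1^2,W_2^2)$ used here are, in order, $(\mu,\omega\mu)$, $(1,\omega)$, $(\omega,\omega\sigma)$, $(\omega\rho,\omega\mu)$ and $(N\omega\rho,N\omega\mu)$.

Apply H\"older's inequality to the first part of $Q$ with \eqref{L4b}, and to the second part with \eqref{L4c} and \eqref{L4a}. This gives $Q\lesssim(\cD XY)^{1/2}$. For $\cC$, write
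$$\rho=\frac{\sqrt\rho}\mu\,\mu^{1/2}(\rho\mu)^{1/2},\qquad1=(\mu\sigma)^{-1/2}\mu^{1/2}\sigma^{1/2}.$$
The first factor in each product is $O(\Gamma)$, by \eqref{N}. Placing $\mu^{1/2}\nabla u$ in $L^2$ and using \eqref{L4c}--\eqref{L4d}, we get $\cC\lesssim\Theta$. The second identity and the Cauchy-Schwarz inequality show that the last integral in \eqref{nonlin} is $O(\Gamma Q)$. This proves \eqref{nonlin}.

Below we set $\Xi=\Theta+1+\cD$, and we denote by $\mathcal{E}$ any quantity that is $O\big(\Xi+(Y\Xi)^{1/2}\big)$.

\medskip
\noindent\textit{Step 2: The equations}

Let $\nabla^\perp=(-\partial_2,\partial_1)$, so that $\Delta u=\nabla\delta+\nabla^\perp\zeta$. By $(H_1)$ and \eqref{pointwise},
$$\frac1\rho\dv S=\nabla\Big(\frac\nu\rho\delta\Big)+\nabla^\perp\Big(\frac\mu\rho\zeta\Big)+\cR,\qquad|\cR|\lesssim\frac\mu\rho|\nabla u||\nabla\psi| .$$
Note that $\mu\le\nu\lesssim\mu$. Set $F=\nabla(\nu\delta/\rho)+\cR$, $y=b\delta$ and $h=\Pi'(\rho)$, so that $\nabla h=\nabla P/\rho$. Take the divergence and the curl of the equation for $D_tu$, and the Laplacian of $D_t\psi=-y$. This gives
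\begin{equation}\label{eqs}
\left\{
\begin{array}{l}
D_t\delta=\dv(\nabla m+F-\nabla h)-\partial_iu_j\partial_ju_i,\\[1mm]
D_t\zeta=\curl\big(\nabla^\perp(\mu\zeta/\rho)+\cR\big)-\delta\zeta,\\[1mm]
D_tq=-\Delta y-(\nabla\delta+\nabla^\perp\zeta)\cdot\nabla\psi-2\nabla u:\nabla^2\psi .
\end{array}\right.
\end{equation}
For a weight $W$ and a function $f$, we will repeatedly use
\begin{equation}\label{rules}
\frac d{dt}\int Wf=\int WD_tf+\int(W-\dot W)\delta f,\qquad\nabla(Wf)=W\nabla f+O\big(W|f||\nabla\psi|\big).
\end{equation}
By $(H_4)$ and \eqref{low}, every fixed weight $W$ satisfies
\begin{equation}\label{press}
\|W\nabla h\|^2\lesssim1+\cD .
\end{equation}

\noindent\textit{Step 3: The gauged energy}

From \eqref{eqs} and \eqref{rules},
$$\frac12\frac{dX}{dt}=T_0+T_1+T_2+T_3+T_4+O(\cC),$$
where
\begin{align*}
T_0&=-\int\nabla(\omega\rho\delta)\cdot\nabla m+\int\nabla(\omega q)\cdot\nabla y-\int\omega q\,\nabla\delta\cdot\nabla\psi,\\
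T_1&=-\int\omega q\,\nabla^\perp\zeta\cdot\nabla\psi,\qquad T_2=-\int\nabla(\omega\rho\delta)\cdot F,\\
T_3&=-\int\nabla^\perp(N\omega\rho\zeta)\cdot\big(\nabla^\perp(\mu\zeta/\rho)+\cR\big),\qquad T_4=\int\nabla(\omega\rho\delta)\cdot\nabla h .
\end{align*}

The choice of $\omega$ matters in $T_0$. We have $\omega\rho\delta=\sqrt\rho\,y$, $\omega q=\sqrt\rho\,m$ and $b\nabla\delta=\nabla y-\dot b\delta\nabla\ell$. The terms $\nabla y\cdot\nabla m$ cancel, and
\begin{align*}
T_0&=\frac12\int\sqrt\rho\,\nabla\ell\cdot(m\nabla y-y\nabla m)-\int\sqrt\rho\,m\nabla\ell\cdot\nabla y+\int\sqrt\rho\,m\,\dot b\,\delta|\nabla\ell|^2\\
&=-\frac12\int\sqrt\rho\,\nabla\ell\cdot\nabla(my)+\int\omega q\,\dot b\,\delta|\nabla\ell|^2 .
\end{align*}
Now $\sqrt\rho\,\nabla\ell=\omega^{-1}\nabla\psi$, $my=\omega^2q\delta$ and $|\dot b||\nabla\ell|^2\lesssim|\nabla\psi|^2$. Integrating by parts and using \eqref{nonlin}, we find
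$$|T_0|\lesssim\int\omega|\delta||q|\big(|q|+|\nabla\psi|^2\big)\lesssim\Theta .$$

The extra weight on the vorticity matters in $T_1$. By \eqref{N}, $(N\mu)^{-1}\lesssim N\sigma$, so
$$|T_1|\le\Big(\int N\omega\mu|\nabla\zeta|^2\Big)^{1/2}\Big(\int\frac\omega{N\mu}q^2|\nabla\psi|^2\Big)^{1/2}\lesssim(Y\Gamma Q)^{1/2}.$$
For the remaining terms, \eqref{rules}, \eqref{press} and the Cauchy-Schwarz inequality give
\begin{align*}
T_2&=-\int\omega\nu|\nabla\delta|^2+O\big((YQ)^{1/2}+Q\big),\\
T_3&=-\int N\omega\mu|\nabla\zeta|^2+O\big((Y\Gamma Q)^{1/2}+\Gamma Q\big),\\
|T_4|&\lesssim(Y+Q)^{1/2}(1+\cD)^{1/2}.
\end{align*}
Since $\nu\ge\mu$, we conclude from \eqref{nonlin} that
\begin{equation}\label{dX}
\frac12\frac{dX}{dt}+Y_u\le\mathcal{E}.
\end{equation}

\noindent\textit{Step 4: The cross term}

Let $\eta=\sqrt\rho\,\sigma$ and $J=\int\eta\,\delta q$. By \eqref{sig},
\begin{equation}\label{eta}
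\eta\le\tfrac12\omega\sqrt\rho,\qquad\eta\sqrt\kappa=\omega\sigma,\qquad\frac{\eta\mu}\rho\le\omega(\mu\sigma)^{1/2},\qquad\eta\lesssim\eta b\le\omega\mu .
\end{equation}
The first relation gives $|J|\le X/4$ and $\int\eta|\nabla u|^2|\nabla^2\psi|\lesssim\cC$. Hence \eqref{eqs} and \eqref{rules} yield
$$\frac{dJ}{dt}=-\int\nabla(\eta q)\cdot(\nabla m+F-\nabla h)+\int\nabla(\eta\delta)\cdot\nabla y-\int\eta\delta\,\Delta u\cdot\nabla\psi+O(\cC).$$
The other three relations in \eqref{eta}, together with \eqref{full}, give in turn
\begin{gather*}
-\int\nabla(\eta q)\cdot\nabla m=-Y_\psi+O\big((YQ)^{1/2}+Q\big),\\
\Big|\int\nabla(\eta q)\cdot F\Big|\lesssim(Y_\psi+Q)^{1/2}(Y_u+Q)^{1/2},\\
\Big|\int\nabla(\eta\delta)\cdot\nabla y\Big|+\Big|\int\eta\delta\,\Delta u\cdot\nabla\psi\Big|\lesssim Y_u+Q .
\end{gather*}
By \eqref{press}, the pressure term is $O\big((Y+Q)^{1/2}(1+\cD)^{1/2}\big)$. Therefore
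\begin{equation}\label{dJ}
\frac{dJ}{dt}+\frac12Y_\psi\le CY_u+\mathcal{E}.
\end{equation}

\noindent\textit{Step 5: Closing the estimate}

Let $\cX=X+\varepsilon J$, with $\varepsilon\in(0,1)$ fixed and small. Combining \eqref{dX} and \eqref{dJ}, and using Young's inequality, we get
$$\frac{d\cX}{dt}+cY\lesssim\Gamma(\cD XY)^{1/2}+1+\cD .$$
A second use of Young's inequality gives
$$\frac{d\cX}{dt}\lesssim\Gamma^2\cD X+1+\cD .$$
By $(H_3)$, \eqref{logineq} with $W_2=\omega^{1/2}$, and \eqref{full},
\begin{equation}\label{Gamma}
\Gamma^2\lesssim1+\|\psi\|_\infty^2\lesssim\log(e+X).
\end{equation}
Thus $d\cX/dt\lesssim(1+\cD)(e+\cX)\log(e+\cX)$, which is \eqref{loglog}.
\end{proof}

\subsection{Global well-posedness}

\noindent\textbf{Proof of Theorem \ref{thm1}.}
Let $0<\tau<\min(1,T^*/2)$ and $\tau\le t<T^*$. By Proposition \ref{first}, there is $t_0\in(t-\tau,t)$ with $\cD(t_0)\lesssim1/\tau$. Inequality \eqref{logineq} with $W_2=\sigma^{1/2}$, together with \eqref{pointwise}, gives $\|\ell(t_0)\|_\infty\le C_\tau$. At time $t_0$, all the weights in $X$ and $\cD$ are therefore bounded above and below. It follows that $X(t_0)\le C_\tau$.

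Integrate \eqref{loglog} over $[t_0,t]$ and use Proposition \ref{first} again. This gives $X(t)\le C_\tau$. By \eqref{Gamma} and \eqref{pointwise}, $\|\ell(t)\|_\infty\le C_\tau$. Since $|\nabla^2\ell|\lesssim|\nabla^2\psi|+|\nabla\psi|^2$, we deduce from \eqref{basic}, \eqref{full} and \eqref{L4b} that
$$\sup_{\tau\le t<T^*}\big(\|\ell(t)\|_\infty+\|(\nabla\ell,u)(t)\|_{H^1}\big)\le C_\tau .$$
Proposition \ref{boot} now bounds $(\ell,u)$ in every $W^{j,\infty}$ on $[2\tau,T^*)$. By Proposition \ref{local}, $T^*=\infty$, and \eqref{bound} follows. Uniqueness and smoothness are part of Proposition \ref{local}. \qed

\medskip
\noindent\textbf{Proof of Corollary \ref{cor1}.}
In case $(i)$, suppose that $\rho\ge\varepsilon$ on $[0,T^*)\times\Omega$ for some $\varepsilon\in(0,1)$. Change the coefficients smoothly on $(0,\varepsilon/2)$, preserving the sign conditions, so that $\mu=1$, $\lambda=0$ and $\kappa=\rho^{-3}$ near $0$. As $\rho\to\infty$, $\psi^2$ is comparable to $\rho^{\beta+2}$. So the new coefficients satisfy $(H_1)$--$(H_3)$.

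The given solution also solves the modified system. By uniqueness it agrees on $[0,T^*)$ with the global solution of Theorem \ref{thm1}. If $T^*$ were finite, \eqref{bound} would contradict Proposition \ref{local}.

In case $(ii)$, suppose that $\rho$ stays in a compact subset of $(0,\infty)$. Change the coefficients outside a larger compact set so that $\mu=1$, $\lambda=0$, $\kappa=1+\rho^{-3}$ and $P=\rho^2$ near $0$ and near infinity. The same argument applies. \qed

\subsection{Finite-energy data and convergence to equilibrium}

\noindent\textbf{Proof of Theorem \ref{thm2}.}
Since $\inf b>0$, the map $\ell\mapsto\psi$ is a bijection of $\R$ with Lipschitz inverse. Choose smooth $\psi_0^k\to\psi(\rho_0)$ in $H^1$ and smooth $z^k\to\sqrt{\rho_0}u_0$ in $L^2$. Define the data by $\psi(\rho_0^k)=\psi_0^k$ and $\sqrt{\rho_0^k}\,u_0^k=z^k$.

The sequence $\log\rho_0^k$ is bounded in $H^1$ and converges to $\log\rho_0$ in $L^2$. By \eqref{trud} and $(H_4)$, $\rho_0^k$ and $\Pi(\rho_0^k)$ converge in every $L^p$, $p<\infty$. So the masses and energies converge, and the data have uniformly bounded size. By \eqref{bound} and the equations, a subsequence of the corresponding solutions converges in $C^\infty_{loc}((0,\infty)\times\T^2)$. The limit $(\rho,u)$ is a solution that satisfies \eqref{bound} and $E(t)\le E(0)$.

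The Korteweg tensor can be written as
$$K=\Big(b\Delta\psi+\frac12|\nabla\psi|^2\Big)\mathrm{Id}-\nabla\psi\otimes\nabla\psi .$$
By Lemma \ref{exp}, $\|b\Delta\psi\|_1+\|S\|_1\lesssim\cD^{1/2}$. The other flux terms in \eqref{NSK} are bounded in $L^1$ by \eqref{basic} and Lemma \ref{exp}. Proposition \ref{first} then bounds all the fluxes of the approximate solutions in $L^2(0,1;L^1)$. Hence $(\rho,\rho u)(t)\to(\rho_0,\rho_0u_0)$ in the sense of distributions as $t\to0$.

The function $\psi(\rho(t))$ is bounded in $H^1$. By compactness and \eqref{trud}, $\rho(t)\to\rho_0$ and $\Pi(\rho(t))\to\Pi(\rho_0)$ in every $L^p$, $p<\infty$. It follows that $(\psi(\rho),\sqrt\rho\,u)(t)$ converges weakly in $H^1\times L^2$ to $(\psi(\rho_0),\sqrt{\rho_0}u_0)$. The inequality $E(t)\le E(0)$ upgrades this to strong convergence.

Now let $t_k\to\infty$. By \eqref{bound}, a subsequence of $(\rho,u)(t_k+\cdot)$ converges in $C^\infty_{loc}(\R\times\T^2)$ to a solution with positive density. By \eqref{V}, the limit satisfies $\nabla u=0$. Since $\int\rho u=0$, its velocity vanishes. The momentum equation then gives $\sqrt\kappa\Delta\psi-\Pi'(\rho)=c_1$ for some constant $c_1$.

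Suppose that $P'\ge0$, so that $\Pi'$ is nondecreasing. Evaluating at a maximum and a minimum point of $\rho$ gives
$$\Pi'(\max\rho)\le-c_1\le\Pi'(\min\rho).$$
Thus $\Pi'(\rho)\equiv-c_1$ and $\Delta\psi=0$. The limit density is constant, and it equals $\int\rho_0$ by conservation of mass. \qed

\section{Appendix: local theory and parabolic regularity}

Here we assume only that the coefficients are smooth, with $\mu>0$, $\mu+\lambda\ge0$ and $\kappa>0$. Local well-posedness is classical; compare \cite{HL,DD,Ko}. We explain how the versions used above follow from the theory of parabolic systems.

Set $w=\nabla\ell$ and $Z=(w,u)$. Adding terms that vanish when $w=\nabla\ell$, we write \eqref{NSK} as
\begin{equation}\label{ext}
\left\{
\begin{array}{l}
\partial_t\ell=\Delta\ell-\dv w-\dv u-u\cdot w,\\[1mm]
\partial_tw=\Delta w-\nabla\dv w-\nabla\dv u-\nabla(u\cdot w),\\[1mm]
\partial_tu=\dfrac\mu\rho\Delta u+\dfrac{\mu+\lambda}\rho\nabla\dv u+\dfrac{b^2}\rho\nabla\dv w+f .
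\end{array}\right.
\end{equation}
The term $f$ is a polynomial in $(Z,\nabla Z)$ whose coefficients are smooth functions of $\ell$. For bounded $\ell$,
\begin{equation}\label{f}
|f|+|\nabla(u\cdot w)|\lesssim|Z||\nabla Z|+|Z|^3+|Z| .
\end{equation}
For any solution of \eqref{ext}, $w-\nabla\ell$ solves the heat equation. So \eqref{ext} is equivalent to \eqref{NSK} when $w=\nabla\ell$ initially.

The second-order part of \eqref{ext} has the symbol $-|\xi|^2$ on $\ell$ and on the component of $w$ orthogonal to $\xi$. It has the symbol $-\mu|\xi|^2/\rho$ on the component of $u$ orthogonal to $\xi$. On the components of $(w,u)$ along $\xi$, the symbol is
$$|\xi|^2\begin{pmatrix}0&1\\-b^2/\rho&-\nu/\rho\end{pmatrix},$$
which has negative trace and positive determinant. Thus \eqref{ext} is parabolic in the sense of Petrovskii. On any compact range of densities, the symbol is even strictly dissipative for the positive quadratic form
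$$\ell^2+\frac{b^2}\rho|w|^2+|u|^2+2\varepsilon\,w\cdot u,$$
provided $\varepsilon>0$ is small. The standard $H^s$ theory of quasilinear parabolic systems (see \cite[Chapter 15]{Ta}) therefore applies to $(\ell,w,u)\in H^3$ and gives the following.

\begin{prop}\label{local}
For $(\log\rho_0,u_0)\in H^4\times H^3$, the problem \eqref{NSK}--\eqref{data} has a unique maximal strong solution on an interval $[0,T^*)$. It satisfies $(\ell,u)\in C^\infty((0,T^*);H^s)$ for every $s$. If $T^*<\infty$, then $\|(\ell,u)(t)\|_{W^{3,\infty}}$ is unbounded as $t\to T^*$.
\end{prop}

\begin{prop}\label{boot}
Suppose that $\|\ell\|_\infty+\|Z\|_{H^1}\le A$ on $[t_0,T^*)$. Then for all $\tau>0$ and $j\in\mathbb{N}$, we have $\|(\ell,u)\|_{W^{j,\infty}}\le C(A,\tau,j)$ on $[t_0+\tau,T^*)$.
\end{prop}

\begin{proof}
The function $Z$ is bounded in $L^\infty_tL^r_x$ for all $2\le r<\infty$. The function $\partial_t\ell=-\dv u-u\cdot w$ is bounded in $L^\infty_tL^2_x$. Hence $\ell$ is uniformly H\"older continuous in $(t,x)$.

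The last two equations of \eqref{ext} then form a linear Petrovskii parabolic system for $Z$, with H\"older continuous coefficients and a source bounded as in \eqref{f}. We apply the interior $W^{2,1}_p$ and Schauder estimates for such systems \cite{So} on a finite sequence of shrinking backward cylinders.

By \eqref{f}, the source is locally bounded in $L^{3/2}$. If it is bounded in $L^p$ with $p<4$, then the $W^{2,1}_p$ estimate and the parabolic Sobolev embedding bound $\nabla Z$ in $L^{p^*}$, where $1/p^*=1/p-1/4$. By \eqref{f}, the source is then bounded in $L^{p'}$ for every $p'<p^*$. After two such steps it is bounded in $L^5$. So $Z$ and $\nabla Z$ are uniformly H\"older continuous, and so is the source.

The identities $\nabla\ell=w$ and $\partial_t\ell=-\dv u-u\cdot w$ transfer each further gain of regularity from $Z$ to the coefficients. Repeated Schauder estimates finish the proof.
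\end{proof}

\end{document}
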